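# Sparsifying random-walk polynomials of undirected and Eulerian graphs in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheng, Cheng, Liu, Peng and Teng sparsify a degree-$d$ random-walk polynomial of an undirected graph in time $O(d^2m\log^2n/\varepsilon^2)$. They conjecture that nearly linear time is possible for degree $n$. We give an algorithm with running time $\tilde O(m+s+n/\varepsilon^2)$, where $s\le d$ is the number of nonzero coefficients. Up to logarithmic factors, this is the size of the input plus the worst-case size of the output. For polynomially bounded degree, the same bound holds for Eulerian directed graphs, with the stronger guarantee of singular-value approximation. A key step shows that every such polynomial can be replaced, for all graphs at once, by one with $\tilde O(1/\varepsilon^2)$ terms.

## 1. Introduction

Let $A$ be a nonnegative $n\times n$ matrix with $m$ nonzero entries. We assume that $A$ is *Eulerian*: for every $v$, row $v$ and column $v$ have the same sum $D_{vv}>0$. Let $D$ be the diagonal matrix of these sums. Undirected graphs are the case $A=A^\top$.

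A *probability polynomial* is $p(z)=\sum_{r=1}^d\alpha_rz^r$ with $\alpha_r\ge0$ and $\sum_r\alpha_r=1$. It is given as a list of its $s$ nonzero terms. We want a sparse approximation to
$$A_p=D\,p(D^{-1}A).$$

Following [APPSV], $\tilde A$ is an *$\varepsilon$-singular-value (SV) approximation* of $A_p$ if, for all $x,y$,
$$2|x^\top(\tilde A-A_p)y|\le\varepsilon\sqrt{x^\top(D-A_pD^{-1}A_p^\top)x}\;\sqrt{y^\top(D-A_p^\top D^{-1}A_p)y}.$$
This implies the usual spectral approximation of the Laplacian $D-A_p$, in both the undirected and the directed case.

**Conventions.** We assume $n,d\ge2$ and $0<\varepsilon\le1/2$. The notation $\tilde O$ hides powers of $\log(nd/\varepsilon)$, and never hides a dependence on the weights or coefficients. We count real arithmetic operations, including reading a binary exponent and drawing a uniform number from $[0,1)$. We write $\mathbb T$ for the complex unit circle.

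### Previous results

- Cheng et al. [CCLPT] handle every $p$ on undirected graphs in time $O(d^2m\log^2n/\varepsilon^2)$, and even monomials in time $\tilde O(m/\varepsilon^4)$. They conjecture that "any degree $n$ random-walk matrix-polynomial can be sparsified in nearly-linear time."
- Jindal and Kolev [JK] handle mixtures of $T$ binomial distributions in time $\tilde O(m/\varepsilon^2+nT/\varepsilon^4)$.
- Jindal, Kolev, Peng and Sawlani [JKPS] handle monomials in time $\tilde O(m+d^2n/\varepsilon^2)$. They also mention a personal communication about logarithmic dependence on $d$ and about general polynomials.
- Murtagh, Reingold, Sidford and Vadhan [MRSV] handle all monomials on undirected graphs with polylogarithmic dependence on $d$.
- Ahmadinejad, Peebles, Pyne, Sidford and Vadhan [APPSV] compute SV sparsifiers of a single power of an Eulerian graph in time $\tilde O(m+n/\varepsilon^2)$, under conditions on the weights and the second singular value. Smaller SV sparsifiers of explicitly given graphs appear in [LWZ, An].

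Applying these results term by term costs at best $\tilde O(m+sn/\varepsilon^2)$, which is quadratic for degree $n$.

For undirected graphs, one can first round the exponents to $\tilde O(1/\varepsilon)$ values (see Section 5.2). Where [APPSV] applies, this gives time $\tilde O(m+s+n/\varepsilon^3)$. I have not seen this bound in print, but I take it as the undirected baseline.

Rounding fails for directed graphs. The first $n$ powers of a directed $n$-cycle are distinct permutation matrices, and a permutation matrix is SV-approximated only by itself.

### New results

**Theorem 1.** Fix $\gamma>0$. There is a randomized algorithm that, given an Eulerian $A$, a probability polynomial $p$ and $\varepsilon$, runs in time
$$\tilde O\big(m+s+(n+d^\gamma)/\varepsilon^2\big).$$
With probability at least $1-1/n$, it returns a nonnegative $\varepsilon$-SV approximation of $A_p$ with $\tilde O(n/\varepsilon^2)$ nonzero entries and the same row and column sums as $A$. The running time is
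$$\tilde O(m+s+n/\varepsilon^2)$$
in each of the following cases:

1. $d\le n^{O(1)}$;
2. the graph is undirected, with any weights and any $d$;
3. the graph is strongly connected with integer weights at most $n^{O(1)}$, with any $d$.

**Corollary 2.** For every undirected graph and every $p$, one can compute with high probability, in time $\tilde O(m+s+n/\varepsilon^2)$, a Laplacian $D-\tilde A$ with $O(n\log n/\varepsilon^2)$ nonzero entries such that
$$(1-\varepsilon)(D-A_p)\preceq D-\tilde A\preceq(1+\varepsilon)(D-A_p).$$

Corollary 2 proves the conjecture of [CCLPT] with the optimal power of $\varepsilon$ (Section 6). For directed graphs, Theorem 1 replaces the product $sn/\varepsilon^2$ by the sum $s+n/\varepsilon^2$. To my knowledge, no nearly linear algorithm was known there even for constant $\varepsilon$.

The hidden logarithmic powers are large, and they depend on $\gamma$ and on the $O(1)$ exponents above. For constant $d$ and $\varepsilon$, the earlier algorithms remain faster.

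The directed case rests on a theorem about scalar polynomials. Call $\tau$ a *score* of the term $r$ in $\sum_j\beta_jz^j$ if
$$\beta_r|z^r-\omega|^2\le\tau\sum_j\beta_j|z^j-\omega|^2\qquad\text{for all }z,\omega\in\mathbb T.$$

**Theorem 3.** Fix $\gamma>0$. Given $p$, $\varepsilon$ and $\eta\in(0,1/2]$, one can compute in time $\tilde O(s+d^\gamma/\varepsilon^2)$, with probability at least $1-\eta$, a probability polynomial $q$ that uses $\tilde O(1/\varepsilon^2)$ of the exponents of $p$ and satisfies
$$2|q(z)-p(z)|\le\varepsilon\,(1-|p(z)|^2)\qquad\text{for all }z\in\mathbb T.\tag{1}$$
The algorithm also returns scores for the terms of $q$ with sum $\tilde O(1)$. Here $\tilde O$ hides powers of $\log(d/(\varepsilon\eta))$.

Sparsifiers for undirected Cayley graphs [KPS, HLMPZ, BKLM], including the optimal abelian ones of [BKMT], correspond to controlling $\operatorname{Re}(q-p)$ relative to $1-\operatorname{Re}p$. Inequality (1) also controls the imaginary part, against a bound that vanishes wherever $|p|=1$. This is what directed graphs require.

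Sparsifying each term of $q$ to accuracy $\varepsilon$ would still cost about $n/\varepsilon^4$. Instead we construct crude but *unbiased* estimates of the terms, each in time $\tilde O(n)$, and average $\tilde O(1/\varepsilon^2)$ of them in total.

## 2. The error measure

For a contraction $W$ on a complex Hilbert space, define
$$\mathcal E_W(x,y)=\|x\|^2+\|y\|^2-2\operatorname{Re}\langle x,Wy\rangle,$$
$$a_W(x)=\min_y\mathcal E_W(x,y)=\|x\|^2-\|W^*x\|^2,\qquad b_W(y)=\min_x\mathcal E_W(x,y)=\|y\|^2-\|Wy\|^2.$$
Let $\operatorname{err}(X,W)$ be the least $c\ge0$ such that
$$2|\langle x,(X-W)y\rangle|\le c\sqrt{a_W(x)\,b_W(y)}\qquad\text{for all }x,y,$$
or $\infty$ if there is none. After normalizing by $D^{-1/2}$ on both sides, $\varepsilon$-SV approximation means $\operatorname{err}\le\varepsilon$. Inequality (1) says $\operatorname{err}(q(z),p(z))\le\varepsilon$ for scalars.

The next lemma collects variants of properties from [APPSV]. We will need part (d) even when $\kappa$ is much larger than $1$.

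**Lemma 4.** The following hold for contractions.

(a) If $\operatorname{err}(X,W)\le\delta$, then $|\mathcal E_X-\mathcal E_W|\le\delta\mathcal E_W$ and $1+\operatorname{err}(Y,W)\le(1+\delta)(1+\operatorname{err}(Y,X))$.

(b) For convex weights $\beta_i$, we have $\operatorname{err}(\sum\beta_iX_i,\sum\beta_iW_i)\le\max_i\operatorname{err}(X_i,W_i)$.

(c) For an isometry $V$, we have $\operatorname{err}(V^*XV,V^*WV)\le\operatorname{err}(X,W)$.

(d) If $\operatorname{err}(X_i,W_i)\le\kappa$ for all $i\le t$, then $\operatorname{err}(X_1\cdots X_t,W_1\cdots W_t)\le\kappa+t\kappa^2/2$.

*Proof.* (a) The first claim holds because $a_W(x)$ and $b_W(y)$ are at most $\mathcal E_W(x,y)$. It implies $a_X\le(1+\delta)a_W$ and $b_X\le(1+\delta)b_W$. Now write $Y-W=(Y-X)+(X-W)$.

(b) Put $W=\sum\beta_iW_i$. Then $\mathcal E_W=\sum\beta_i\mathcal E_{W_i}$, so $a_W\ge\sum\beta_ia_{W_i}$ and $b_W\ge\sum\beta_ib_{W_i}$. Apply Cauchy–Schwarz.

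(c) We have $a_W(Vx)\le a_{V^*WV}(x)$ and $b_W(Vy)\le b_{V^*WV}(y)$.

(d) Put $\Delta_i=X_i-W_i$, $x_i=(W_1\cdots W_{i-1})^*x$ and $y_i=W_{i+1}\cdots W_ty$. Let $a_i=a_{W_i}(x_i)$ and $b_i=b_{W_i}(y_i)$. By telescoping, $\sum a_i=a_{W_1\cdots W_t}(x)$ and $\sum b_i=b_{W_1\cdots W_t}(y)$.

Expand $\prod(W_i+\Delta_i)$, and group the terms by their first and last factor $\Delta$:
$$\Big\langle x,\Big(\prod X_i-\prod W_i\Big)y\Big\rangle=\sum_i\langle x_i,\Delta_iy_i\rangle+\sum_{i<j}\langle\Delta_i^*x_i,\;X_{i+1}\cdots X_{j-1}\Delta_jy_j\rangle.$$
The hypothesis gives $\|\Delta_i^*x_i\|\le\frac\kappa2\sqrt{a_i}$ and $\|\Delta_jy_j\|\le\frac\kappa2\sqrt{b_j}$. So twice the absolute value is at most
$$\kappa\sum_i\sqrt{a_ib_i}+\frac{\kappa^2}2\sum_i\sqrt{a_i}\sum_j\sqrt{b_j}.$$
Cauchy–Schwarz finishes the proof. ∎

We use the finite unitary dilation theorem [Eg]. For every matrix contraction $W$, there are a finite unitary matrix $U$ and an isometry $V$ with $W^r=V^*U^rV$ for $0\le r\le d$.

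**Lemma 5.** Let $W$ be a matrix contraction, and let $p$ and $q=\sum\beta_rz^r$ be probability polynomials.

(a) If (1) holds, then $\operatorname{err}(q(W),p(W))\le\varepsilon$.

(b) If $\tau$ is a score of $r$ in $q$, then $\beta_r\mathcal E_{W^r}\le\tau\,\mathcal E_{q(W)}$.

*Proof.* (a) In an eigenbasis of $U$, inequality (1) and Cauchy–Schwarz give $\operatorname{err}(q(U),p(U))\le\varepsilon$. Apply Lemma 4(c).

(b) Expand the definition of a score and maximize over $\omega$. This gives $|\tau q(z)-\beta_rz^r|\le\tau-\beta_r$ on $\mathbb T$. By dilation, $\|\tau q(W)-\beta_rW^r\|\le\tau-\beta_r$. Hence $\tau\mathcal E_{q(W)}-\beta_r\mathcal E_{W^r}\ge0$. ∎

## 3. Sparsifying the coefficients

A *signed set* is a nonzero vector $c\in\{-1,0,1\}^d$. Its *value* is $\sum_rc_rr$, and it is *balanced* if $\sum_rc_r=0$. A *relation* is a balanced signed set of value zero.

We move coefficient mass along relations, as [CGPSSW] move edge weight along short cycles. Short relations among generators are also used to bound sampling probabilities for Cayley graphs [HLMPZ, BKLM].

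**Lemma 6.** Let $c$ be a relation with support $R$, where $|R|\le B$. For $z,\omega\in\mathbb T$, put $e_r=|z^r-\omega|^2$. Then
$$e_r\le B\sum_{j\in R\setminus\{r\}}e_j\qquad(r\in R),\tag{2}$$
$$\Big|\sum_rc_rz^r\Big|\le\frac B4\sum_{r\in R}e_r.\tag{3}$$

*Proof.* Put $u_r=z^r/\omega$. The positive and negative supports $R^+,R^-$ have equal size and equal sum. Therefore $\prod_{R^+}u_r=\prod_{R^-}u_r$.

Each $u_r$ is thus a product of the other $u_j^{\pm1}$, so $|u_r-1|\le\sum_{j\ne r}|u_j-1|$. Squaring gives (2).

For $v_1,\dots,v_h\in\mathbb T$, the identity $\prod_jv_j-1=\sum_j(v_j-1)\prod_{i<j}v_i$ gives
$$\Big|\prod_jv_j-1-\sum_j(v_j-1)\Big|\le\sum_{i<j}|v_i-1||v_j-1|\le\frac h2\sum_j|v_j-1|^2.$$
Apply this to $R^+$ and to $R^-$, with $h\le B/2$, and subtract. The products cancel, which gives (3). ∎

### 3.1 Finding relations

A *$(B,\mu,\lambda)$-finder* is a deterministic algorithm that takes $B$ distinct exponents in $\{1,\dots,d\}$. In time $O(\lambda B)$, it returns at least $\mu B$ relations among them with disjoint supports.

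**Lemma 7.** For every fixed integer $t\ge1$, there are finders with

(a) $B=O(d^{1/t})$, $\mu=4^{-t}$ and $\lambda=O(\log d)$;

(b) $B=O(\log^td)$, $\mu=1/B$ and $\lambda=O(d^{1/t}\log^2d)$.

*Proof.* Both algorithms maintain signed sets with disjoint supports and values in an interval $[0,V]$. They start from singletons, with $V=d$.

(a) We use differencing, as in [KK]. Put $h=\lceil d^{1/t}\rceil$ and $B=4^th$. In a round with $N$ signed sets, sort them by value, pair consecutive ones, and subtract within each pair. The $N/2$ differences have nonnegative values with sum at most $V$. Keep the $N/4\ge h$ smallest. Their values are at most $V/(h+1)$.

After $t$ rounds there are $h$ balanced signed sets. Their values are integers in $[0,d/(h+1)^t]$, so they are zero.

(b) We use a block recursion in the style of [BKW]. Let $h$ be least with $(2^h-1)/h>d^{1/t}$, and put $B=2h^t$. First pair the exponents and subtract, obtaining $h^t$ balanced signed sets.

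In each of $t$ rounds, split the signed sets into groups of size $h$. The $2^h$ subset sums of a group lie in $[0,hV]$. By sorting, find two distinct subsets whose sums differ by at most $hV/(2^h-1)$, and replace the group by their difference.

The last signed set is balanced and has nonnegative value less than $1$, so it is a relation. The time is $O(Bh2^h)$, where $h=O(\log d)$ and $2^h=O(hd^{1/t})$. ∎

### 3.2 Finding terms with small scores

**Lemma 8.** Suppose we have a $(B,\mu,\lambda)$-finder and $N\ge2B$ terms with positive coefficients $\alpha_r$ of any total. In time $\tilde O(\lambda N/\mu)$ we can select at least $\mu N/4$ terms such that, with probability at least $1-\eta$, the number $16B^2/(\mu N)$ is a score of each.

*Proof.* Sort the terms by decreasing coefficient. Form consecutive groups $G_1,\dots,G_B$ of size $g=\lfloor N/B\rfloor\ge N/(2B)$, ignoring the remaining terms.

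In one *trial*, order each group uniformly and independently. Equal positions form $g$ transversals, each of size $B$. Run the finder on every transversal. In each relation found, mark the term from the latest group. Every trial marks at least $\mu Bg\ge\mu N/2$ terms.

Let $\rho_r$ be the probability that $r\in G_i$ is marked. For $j<i$, the member $r_j\in G_j$ of the transversal containing $r$ is uniform in $G_j$, and $\alpha_{r_j}\ge\alpha_r$. If $r$ is marked, (2) gives $\alpha_re_r\le B\sum_{j<i}\alpha_{r_j}e_{r_j}$. Taking expectations shows that, for all $z,\omega\in\mathbb T$,
$$\rho_r\alpha_re_r\le\frac Bg\sum_j\alpha_je_j.\tag{4}$$

Run $O(\mu^{-1}\log(N/\eta))$ trials, and select the terms marked in at least a $\mu/4$ fraction of them. The marking frequencies sum to at least $\mu N/2$, so at least $\mu N/4$ terms are selected.

By a Chernoff bound, with probability at least $1-\eta$ every selected term has $\rho_r\ge\mu/8$. Then (4) gives the claimed score. ∎

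### 3.3 Removing terms

**Lemma 9.** With a $(B,\mu,\lambda)$-finder, we can compute in time $\tilde O(\lambda s/\mu^3)$, with probability at least $1-\eta$, a probability polynomial $q$ satisfying (1). It uses at most
$$N_0=C(B/\mu)^5\varepsilon^{-2}\log(d/\eta)$$
of the exponents of $p$, where $C$ is an absolute constant.

*Proof.* We describe one round, applied to a current polynomial $p$ with $N>N_0$ terms.

*The update.* By Lemma 8, find at least $\mu N/4$ terms with score $\tau=16B^2/(\mu N)$. Split them into blocks of size $B$, ignoring an incomplete block, and run the finder on each. This gives $J\ge\mu^2N/8$ relations $c^1,\dots,c^J$ with disjoint supports $R_j$. Put
$$h_j(z)=\Big(\min_{r\in R_j}\alpha_r\Big)\sum_rc^j_rz^r.$$

Choose independent uniform signs $\sigma_j$. Both $p+\sum\sigma_jh_j$ and $p-\sum\sigma_jh_j$ are probability polynomials. For each $j$, at least one of them loses a term of $R_j$. Let $p'$ be the one with fewer terms. It has at most $N-J/2\le(1-\mu^2/16)N$ terms.

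*The error at one point.* Since $p$ has at least two terms, $1-|p|^2$ has finitely many zeros on $\mathbb T$. Away from them, define $f_j=2h_j/(1-|p|^2)$.

Given such a $z$, choose $\omega\in\mathbb T$ with $p(z)=|p(z)|\omega$. Then
$$E:=\sum_r\alpha_re_r=2(1-|p(z)|)\le2(1-|p(z)|^2).$$
By (3), $|f_j(z)|\le B\sum_{r\in R_j}\alpha_re_r/E$. Consequently
$$\sum_j|f_j(z)|\le B,\qquad|f_j(z)|\le B^2\tau,\qquad\sum_j|f_j(z)|^2\le\frac{16B^5}{\mu N}.\tag{5}$$

*The error on the whole circle.* The real and imaginary parts of each $f_j$ are bounded by $B$, and they are ratios of real trigonometric polynomials of degree at most $d$. For each such function, cut the circle at the zeros of the denominator and the isolated zeros of the derivative. This gives $O(d)$ arcs on which the function is monotone. Subdivide them into $O(dBJN)$ arcs on which it varies by at most $1/(2JN)$.

Take the common refinement for all $2J$ functions. It has $d^{O(1)}$ arcs, because $B,J,N\le d$. On each arc, $\sum\sigma_jf_j$ varies by at most $1/N$, whatever the signs are.

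Apply Hoeffding's inequality and (5) at one point of each arc. With probability at least $1-\eta/(2d)$,
$$\sup_z\Big|\sum_j\sigma_jf_j(z)\Big|\le\varepsilon_N:=O\left(\sqrt{\frac{B^5\log(d/\eta)}{\mu N}}\right).$$
This event is unchanged when all signs are reversed. On it, continuity gives $2|p'-p|\le\varepsilon_N(1-|p|^2)$ on all of $\mathbb T$.

*Iteration.* Repeat until at most $N_0$ terms remain, using failure probability $\eta/(2d)$ in Lemma 8. There are at most $d$ rounds.

Since $N$ shrinks by the factor $1-\mu^2/16$ in each round, the errors sum to $O(\mu^{-2}\varepsilon_{N_0})$. This is at most $\varepsilon/2$ for large $C$. Lemma 4(a), applied to scalars, bounds the total error by $e^{\varepsilon/2}-1\le\varepsilon$. The values of $N$ sum to $O(s/\mu^2)$, which gives the running time. ∎

**Proof of Theorem 3.** Put $t=\lceil6/\gamma\rceil$. Apply Lemma 9 twice, each time with accuracy $\varepsilon/3$.

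The first application uses finder (a). It takes time $\tilde O(s)$ and leaves $\tilde O(d^{5/t}/\varepsilon^2)$ terms. The second uses finder (b). It takes time $\tilde O(d^{6/t}/\varepsilon^2)$ and leaves $\tilde O(1/\varepsilon^2)$ terms. Lemma 4(a) gives (1).

To obtain scores, apply Lemma 8 to $q$ with finder (b), remove the selected terms, and repeat. A score in a subsum is also a score in $q$. After $O(\mu^{-1}\log d)$ calls, fewer than $2B$ terms remain, and we give each of them score $1$.

A term removed when $N$ terms remain receives score $16B^2/(\mu N)$. The total is therefore at most
$$2B+\frac{16B^2}\mu\sum_{i\le d}\frac1i=\tilde O(1).$$
Divide the failure probability among all the calls. ∎

## 4. Unbiased sparse estimates

Fix $D$. A *walk matrix* is a matrix $W=D^{-1/2}AD^{-1/2}$, where $A\ge0$ has row and column sums $D_{vv}$. Walk matrices are contractions, and they are closed under products and convex combinations. Set
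$$k=\lfloor\log_2d\rfloor+1,\qquad\delta=\frac{\varepsilon}{50k^2},\qquad\nu=n\lceil\log_2(d/\varepsilon)\rceil.$$
In this section, "with high probability" means with failure probability at most $\nu^{-c}$, for a large constant $c$.

View $A$ as a bipartite graph whose left vertices are the rows and whose right vertices are the columns. For a real function $f=(f_L,f_R)$ on these $2n$ vertices, put
$$Q_A(f)=\sum_{u,v}A_{uv}(f_L(u)-f_R(v))^2=\mathcal E_W(D^{1/2}f_L,D^{1/2}f_R).$$
If $W'$ corresponds to $A'$, then $\operatorname{err}(W',W)\le\kappa$ is equivalent to
$$2|f_L^\top(A'-A)g_R|\le\kappa\sqrt{Q_A(f)Q_A(g)}\qquad\text{for all real }f,g.\tag{6}$$
In matrix form, let $L_W=\begin{pmatrix}I&-W\\-W^\top&I\end{pmatrix}$. The condition is that
$$2\begin{pmatrix}0&W'-W\\0&0\end{pmatrix}=L_W^{1/2}KL_W^{1/2}\quad\text{for some }K\text{ with }\|K\|\le\kappa.\tag{7}$$
We may take $K$ to be the left side multiplied on both sides by $L_W^{+/2}$, the square root of the pseudoinverse. This $K$ is real and linear in $W'-W$. In particular, real test vectors suffice.

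### 4.1 Removing the dependence on weights

The next lemma adapts the contraction of heavy edges in [ST] so that all degrees are preserved.

**Lemma 10.** Given a walk matrix $W$ with $m$ nonzero entries, we can find in time $\tilde O(m)$ a walk matrix $W'$ with $\operatorname{err}(W',W)\le\delta$, and a decomposition
$$A'=F+\sum_iw_iG_i.$$
Here $F\ge0$ is supported on a forest and $w_i>0$. The $G_i$ are simple unweighted bipartite graphs, with $\tilde O(m)$ edges and $\tilde O(n)$ non-isolated vertices in total.

*Proof.* Let $T$ be a maximum-weight spanning forest of the bipartite graph $A$. Every edge on the tree path between the ends of a non-tree edge is at least as heavy as that edge. Choose an integer $\ell=O(\log(n/\delta))$ such that $\Lambda=2^\ell$ satisfies
$$8n^3(\ell+2)\sqrt{2n/\Lambda}\le\delta.\tag{8}$$
An *$i$-cluster* is a component of the subforest of $T$ formed by the edges of weight at least $\Lambda2^i$. In each $i$-cluster, choose one representative on each side that the cluster meets.

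*Rerouting.* Consider a non-tree edge $(u,v)$ with weight in $[2^h,2^{h+1})$. Split its weight into distinct powers $2^i$ with $h-\ell\le i\le h$, and a remainder less than $2^{h-\ell}$. Give each positive portion a route from $u$ to $v$:

- The remainder uses the tree path. So does a portion $2^i$ when $u$ and $v$ lie in the same $i$-cluster.
- Any other portion $2^i$ follows the tree from $u$ to the left representative $u'$ of its $i$-cluster. It then takes a new edge to the right representative $v'$ of the $i$-cluster of $v$, and follows the tree to $v$.

For a portion of size $w$, subtract $w$ from $(u,v)$, and alternately add and subtract $w$ along its route. This preserves all degrees, and a new edge receives $+w$.

Every tree edge on the route has original weight at least $\Lambda w$. There are at most $n^2(\ell+2)\le\Lambda$ portions, so the final tree weights $F$ are nonnegative.

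*Error.* Let $\Delta$ be the change caused by one portion, and suppose $Q_A(f),Q_A(g)\le1$. Since $\Delta$ has zero row and column sums, we may shift $f$ and $g$ by constants so that $f(u)=g(v)=0$.

Put $\sigma=\sqrt{2n/(\Lambda w)}\le w^{-1/2}$. By Cauchy–Schwarz, each function varies by at most $\sigma$ along a tree segment of the route. Each varies by at most $w^{-1/2}$ across $(u,v)$.

Hence $|f|\le\sigma$ on the segment starting at $u$, and $|g|\le\sigma$ on the segment ending at $v$. Both are at most $2w^{-1/2}$ on the whole route. Each of the at most $2n$ edges of the route therefore contributes at most $w\cdot\sigma\cdot2w^{-1/2}$, and
$$|f_L^\top\Delta g_R|\le4n\sqrt{2n/\Lambda}.$$
Summing over portions and using (8) proves (6) with $\kappa=\delta$.

*Size.* The new edges from portions $2^i$ form a multigraph on the representatives of $i$-clusters. If such an edge touches a cluster, the tree path from $u$ to $v$ leaves that cluster through an edge of weight in $[2^i,\Lambda2^i)$.

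Each tree edge lies in this range for $\ell$ values of $i$. So the multigraphs have $O(n\ell)$ non-isolated vertices in total. Writing multiplicities in binary splits each one into $O(\log n)$ simple graphs.

*Time.* Process the values of $i$ that occur in decreasing order, maintaining the clusters by union–find. The routes need not be traversed: $F$ is determined by the degree constraints, and is found by stripping leaves of $T$. ∎

### 4.2 Estimating one matrix

We use expander decomposition [SW] in the following form. Given a graph with $m'$ edges, one can partition its vertices in time $m'\log^{O(1)}m'$, with failure probability $(m')^{-c}$, so that two conditions hold:

- each part induces a subgraph of conductance $\Omega(1/\log^3m')$;
- at most $m'/2$ edges run between parts.

Alternating along cycles inside expanders is also the basis of the sparsifier in [APPSV]. Here we use it to build a reusable sampler.

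**Lemma 11.** For $W'$ as in Lemma 10, we can build in time $\tilde O(m)$, with high probability, a *sampler*. Each call takes time $\tilde O(n)$ and returns an independent walk matrix $C$ with $\tilde O(n)$ nonzero entries such that
$$\mathbb E\,C=W',\qquad\operatorname{err}(C,W')\le\tilde O(1)\ \text{ always}.$$

*Proof.* Apply expander decomposition to the disjoint union of the $G_i$. Remove the edges inside parts, and repeat until at most $\nu$ edges remain. This writes $A'$ as a fixed nonnegative matrix with $\tilde O(n)$ entries plus a weighted sum of graphs $H$. Each $H$ has conductance at least $\phi=1/\tilde O(1)$, and $\sum_H|V(H)|=\tilde O(n)$.

In each $H$, remove edge-disjoint cycles by depth-first search until a forest $F_H$ remains. The cycles have even length. Assign their edges alternately to $H^0$ and $H^1$. These two graphs have equal degrees, and each has at most half the edges of $H$.

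Repeat recursively on $H^0$ and $H^1$, and store the recursion tree. This takes time $\tilde O(|E(H)|)$. Define
$$S(H)=F_H+2S(H^\xi),\qquad S(\emptyset)=0,$$
where $\xi$ is a fresh fair bit. By induction, $S(H)$ is nonnegative, has the degrees of $H$, and has mean $H$. It is a sum of $O(\log n)$ weighted forests on $V(H)$. The sampler replaces every $H$ by $S(H)$.

To bound the error on one $H$, shift $f$ and $g$ to have degree-weighted mean zero on $H$. This does not change $f_L^\top(S(H)-H)g_R$. Cheeger's inequality gives
$$\sum_v\deg_H(v)f(v)^2\le2\phi^{-2}Q_H(f),$$
and likewise for $g$. Applying Cauchy–Schwarz separately to $S(H)$ and to $H$, we get
$$2|f_L^\top(S(H)-H)g_R|\le8\phi^{-2}\sqrt{Q_H(f)Q_H(g)}.$$
Sum over the weighted pieces and use Cauchy–Schwarz again. This gives (6), relative to $A'$, with $\kappa=8\phi^{-2}$. ∎

### 4.3 Estimating a product

The next construction is a randomized, continuous analogue of the derandomized products in [RV, MRSV].

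**Lemma 12.** Given samplers for walk matrices $W_1,\dots,W_t$ with $t\le k$, we can draw in time $\tilde O(n)$ a walk matrix $Z$ with $\tilde O(n)$ nonzero entries such that
$$\mathbb E\,Z=W_1\cdots W_t,\qquad\operatorname{err}(Z,W_1\cdots W_t)\le\tilde O(1)\ \text{ always}.$$

*Proof.* Draw $C_1,\dots,C_t$ independently from the samplers. Let $\Omega$ be a union of consecutive intervals $\Omega_v$ of lengths $D_{vv}$. Let $V:\mathbb C^n\to L^2(\Omega)$ be the isometry sending the $v$th basis vector to $\mathbf 1_{\Omega_v}/\sqrt{D_{vv}}$. The projection $P=VV^*$ averages a function over each $\Omega_v$.

For each $i$, define a bijection $T_i$ of $\Omega$. For every nonzero entry $(u,v)$ of $D^{1/2}C_iD^{1/2}$, it translates a subinterval of $\Omega_u$ of that length onto a subinterval of $\Omega_v$. This is possible because the row and column sums equal the interval lengths. The unitary operator $U_if=f\circ T_i$ satisfies $V^*U_iV=C_i$.

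For $i<t$, choose an independent uniform $\theta_i\in[0,1)$. Let $R_i$ be the unitary operator induced by rotating every $\Omega_v$ cyclically by the fraction $\theta_i$ of its length. Put
$$Z=V^*U_1R_1U_2\cdots R_{t-1}U_tV.$$

*Size and time.* The product between $V^*$ and $V$ is induced by a piecewise translation $\Phi$ of $\Omega$. Composing bijective piecewise translations at most adds their numbers of pieces, and can be done by sorting breakpoints. So $\Phi$ has $\tilde O(n)$ pieces and is computed in time $\tilde O(n)$.

The $(u,v)$ entry of $D^{1/2}ZD^{1/2}$ is the length of $\Omega_u\cap\Phi^{-1}(\Omega_v)$. Hence $Z$ is a walk matrix with $\tilde O(n)$ nonzero entries.

*Mean.* We have $\mathbb E R_i=P$. Thus $\mathbb E[Z\mid C_1,\dots,C_t]=C_1\cdots C_t$, and independence gives $\mathbb EZ=W_1\cdots W_t$.

*Error.* Since $R_iP=PR_i=P$, we have $R_i-P=(I-P)R_i(I-P)$. Therefore $\operatorname{err}(R_i,P)\le2$.

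Lemma 4(d), with $2t-1$ factors, and Lemma 4(c) give $\operatorname{err}(Z,C_1\cdots C_t)\le4t$. Lemma 4(d) also gives $\operatorname{err}(C_1\cdots C_t,W_1\cdots W_t)=\tilde O(1)$. Combine these by Lemma 4(a). ∎

### 4.4 Averaging

We use the matrix Bernstein inequality [Tr, Theorem 1.6]. Let $Y_i$ be independent mean-zero real $N\times N$ matrices with $\|Y_i\|\le R$. Suppose $\sum\mathbb EY_iY_i^\top$ and $\sum\mathbb EY_i^\top Y_i$ have norm at most $\sigma^2$. Then
$$\Pr\Big[\Big\|\sum Y_i\Big\|\ge\delta\Big]\le2N\exp\Big(-\frac{\delta^2}{2\sigma^2+2R\delta/3}\Big).$$

**Lemma 13.** Let $X=\sum\beta_iX_i$ be a convex combination of walk matrices, with $\beta_i>0$ and $\beta_i\mathcal E_{X_i}\le\tau_i\mathcal E_X$. Let $\kappa\ge1$ and
$$N_i=\lceil C\kappa^2\tau_i\delta^{-2}\log\nu\rceil$$
for a large constant $C$. Let $Z_{ij}$, for $j\le N_i$, be independent walk matrices with mean $X_i$ and $\operatorname{err}(Z_{ij},X_i)\le\kappa$. Then, with high probability,
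$$\operatorname{err}\Big(\sum_{i,j}\frac{\beta_i}{N_i}Z_{ij},\;X\Big)\le\delta.$$

*Proof.* Let $K_{ij}$ be the mean-zero matrix that represents $Z_{ij}-X_i$ in (7). Put
$$F_i=\sqrt{\beta_i/N_i}\;L_X^{+/2}L_{X_i}^{1/2},\qquad Y_{ij}=F_iK_{ij}F_i^\top.$$
Since $\ker L_X\subseteq\ker L_{X_i}$, the matrix $\sum Y_{ij}$ represents the total error in (7).

We have $\|F_i\|^2\le\tau_i/N_i\le\rho$, where $\rho=\delta^2/(C\kappa^2\log\nu)$. Also $\sum_iN_iF_iF_i^\top\preceq I$.

Thus $\|Y_{ij}\|\le\kappa\rho$, and both $Y_{ij}Y_{ij}^\top$ and $Y_{ij}^\top Y_{ij}$ are at most $\kappa^2\rho F_iF_i^\top$. Apply Bernstein's inequality with $R=\kappa\rho$ and $\sigma^2=\kappa^2\rho$. ∎

## 5. Proof of Theorem 1 and Corollary 2

### 5.1 The general algorithm

Let $W=D^{-1/2}AD^{-1/2}$, so that $A_p=D^{1/2}p(W)D^{1/2}$.

**Step 1: reduce the polynomial.** By Theorem 3 and Lemma 5, compute a probability polynomial $q=\sum\beta_rz^r$ with $\tilde O(1/\varepsilon^2)$ terms, and numbers $\tau_r$, such that
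$$\operatorname{err}(q(W),p(W))\le\frac\varepsilon{10},\qquad\beta_r\mathcal E_{W^r}\le\tau_r\mathcal E_{q(W)},\qquad\sum_r\tau_r=\tilde O(1).\tag{9}$$
This takes time $\tilde O(s+d^\gamma/\varepsilon^2)$.

**Step 2: build samplers for the powers of two.** Apply Lemmas 10 and 11 to $W$, obtaining $W_0$ and its sampler.

Given a sampler for $W_j$, Lemma 12 supplies unbiased estimates of $W_j^2$. By Lemma 13 with a single term, the average of $\tilde O(1/\varepsilon^2)$ of them has error at most $\delta$ relative to $W_j^2$. Apply Lemmas 10 and 11 to this average, obtaining $W_{j+1}$ and its sampler. Constructing $W_0,\dots,W_{k-1}$ takes time $\tilde O(m+n/\varepsilon^2)$.

Put $\delta_j=\operatorname{err}(W_j,W^{2^j})$. Then $\delta_0\le\delta$, and Lemma 4(a,d) gives
$$1+\delta_{j+1}\le(1+\delta_j+\delta_j^2)(1+\delta)^2.$$
If $\delta_j\le4k\delta$, then $\delta_j^2\le\delta$ and $\delta_{j+1}\le\delta_j+4\delta$. By induction, $\delta_j\le4(j+1)\delta$ for $j<k$.

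**Step 3: average.** For each exponent $r$ of $q$, let $X_r$ be the product of the $W_j$ over the nonzero binary digits $j$ of $r$, in increasing order. Put $X=\sum\beta_rX_r$. These matrices are never formed. By Lemma 4(d),
$$\operatorname{err}(X_r,W^r)\le4k\delta+k(4k\delta)^2/2\le5k\delta\le\varepsilon/10.$$
Lemma 4(b) then gives $\operatorname{err}(X,q(W))\le\varepsilon/10$. By Lemma 4(a) and (9), we have $\beta_r\mathcal E_{X_r}\le2\tau_r\mathcal E_X$.

Apply Lemma 13, drawing the estimates of each $X_r$ by Lemma 12. The number of estimates is
$$\sum_r\big(1+\tilde O(\tau_r/\varepsilon^2)\big)=\tilde O(1/\varepsilon^2).$$
Each has size and cost $\tilde O(n)$. Their weighted average $\tilde W$ is a walk matrix, and Lemma 4(a) gives
$$1+\operatorname{err}(\tilde W,p(W))\le(1+\delta)(1+\varepsilon/10)^2\le1+\varepsilon.$$
Output $D^{1/2}\tilde WD^{1/2}$.

There are $O(\nu^2)$ calls that can fail. Each fails with probability at most $\nu^{-c}$, conditioned on the past. So the algorithm succeeds with probability at least $1-1/n$. We stop any run that exceeds the time bound.

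This proves the general bound. Case 1 follows by choosing $\gamma$ with $d^\gamma\le n$.

### 5.2 Undirected graphs of any degree

It suffices to obtain (9) in time $\tilde O(s)$. Now $W$ is symmetric, with eigenvalues $x\in[-1,1]$.

Put $\theta=\varepsilon/20$. In each exponent $r$, keep the leading $\lceil\log_2(1/\theta)\rceil+1$ binary digits and the last digit, and set the other digits to zero. The result $r'$ has the parity of $r$ and satisfies $r'\le r\le(1+\theta)r'$. The polynomial $q=\sum\alpha_rz^{r'}$ has $O(\varepsilon^{-1}\log d)$ terms.

With $y=|x|^{r'}$, we have
$$|x^{r'}-x^r|\le y(1-y^\theta)\le\theta y\ln(1/y)\le\theta(1-y)\le\theta(1-|x|^r).$$
Summing gives $|q(x)-p(x)|\le\theta(1-|p(x)|)\le\theta(1-p(x)^2)$. Diagonalizing $W$ gives the first part of (9).

Write $q=\sum\beta_rz^r$, and group its exponents by parity and binary length. If $r$ and $j$ lie in the same group, then $r\le2j$, and
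$$1-\sigma x^r\le2(1-\sigma x^j)\qquad(\sigma=\pm1).$$
Indeed, if $\sigma x^r\ge0$, this follows from $1-|x|^{2j}\le2(1-|x|^j)$. Otherwise the left side is at most $2$ and the right side is at least $2$.

The matrices $L_{W^r}$ have a common eigenbasis, with eigenvalues $1\mp x^r$. So the second part of (9) holds with $\tau_r=2\beta_r/\sum_j\beta_j$, where the sum is over the group of $r$. These numbers total at most $4k$. This proves case 2.

**Proof of Corollary 2.** Run case 2 with accuracy $\varepsilon/8$, and replace the output by its symmetric part. Lemma 4(a) with $x=y$ shows that its Laplacian is within a factor $1\pm\varepsilon/8$ of $D-A_p$.

An explicit undirected graph with $m'$ edges can be sparsified to $O(n\log n/\varepsilon^2)$ edges in time $\tilde O(m'+n/\varepsilon^2)$ [JKPS, Section 4]. Do this with accuracy $\varepsilon/8$, and divide by $(1+\varepsilon/8)^2$.

The resulting Laplacian $L'$ satisfies $(1-\varepsilon)(D-A_p)\preceq L'\preceq D-A_p$. Its diagonal is therefore at most $D$, so $\tilde A=D-L'$ is nonnegative. ∎

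### 5.3 Bounded integer weights and any degree

We reduce the degree to $n^{O(1)}\log(1/\varepsilon)$. Let $S=\operatorname{tr}D$, and let $h\le n$ be the period of the graph.

Let $\Pi$ be the orthogonal projection onto the vectors $D^{1/2}f$ with $f$ constant on each cyclic class. Both $W$ and $W^\top$ cyclically shift the values of such an $f$. So $\Pi$ commutes with $W$, and $W^h\Pi=\Pi$. Put $Y=W(I-\Pi)$.

Take a complex unit vector $x=D^{1/2}f$ with $\Pi x=0$. For a suitable $z\in\mathbb T$,
$$\xi^2:=2-2|x^*Wx|=\sum_{u,v}A_{uv}|f_u-zf_v|^2.$$
All weights are at least $1$, so $|f_u-zf_v|\le\xi$ on every arc.

Two vertices $u,u'$ in the same cyclic class have walks of equal length to a common vertex. A shortest such pair of walks has length at most $n^2$, because it repeats no ordered pair of vertices. Hence $|f_u-f_{u'}|\le2n^2\xi$.

Since $f$ has weighted mean zero on each class, $|f_u|\le2n^2\xi$ for all $u$. Thus $1\le4n^4S\xi^2$. The numerical radius $w(Y)=\max_{\|x\|=1}|x^*Yx|$ is therefore at most $1-1/(8n^4S)$.

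Berger's power inequality [Pe] gives $\|Y^r\|\le2w(Y)^r$. So $\|Y^r\|\le\varepsilon/24$ for all $r\ge r_0$, where $r_0=O(n^4S\log(1/\varepsilon))$.

Replace each exponent $r\ge r_0$ by the $r'\in[r_0,r_0+h)$ congruent to it modulo $h$. Then $W^{r'}-W^r=Y^{r'}-Y^r$ has norm at most $\varepsilon/12$, and is annihilated by $\Pi$ on both sides. Also, $a_{W^r}(x)$ and $b_{W^r}(x)$ are at least $\frac12\|(I-\Pi)x\|^2$ for every $x$. Hence $\operatorname{err}(W^{r'},W^r)\le\varepsilon/3$.

By Lemma 4(b), the same bound holds for the whole polynomial. Apply Section 5.1 to the new polynomial with accuracy $\varepsilon/3$ and a small enough constant $\gamma$. This proves case 3. ∎

## 6. Tightness

**The term $n/\varepsilon^2$ is necessary, even when $m=O(n)$.** Take the star with $n$ leaves and $p=z^2$. On the leaves, $D-A_p=I-\mathbf 1\mathbf 1^\top/n$, and the centre is isolated.

Consider any Laplacian within a factor $1\pm\varepsilon$ of this one. Its off-diagonal entries have absolute sum equal to its trace, which is at least $(n-1)/2$. Their Frobenius norm is at most $1+\varepsilon\sqrt n$. By Cauchy–Schwarz, $\Omega(\min\{n^2,n/\varepsilon^2\})$ of them are nonzero. So for $\varepsilon\ge n^{-1/2}$, the bound $\tilde O(m+s+n/\varepsilon^2)$ matches the input size plus the worst-case output size, up to logarithmic factors.

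**The power $\varepsilon^{-2}$ in Theorem 3 is necessary.** Let $p$ be uniform on $d$ exponents, and let $q$ have $K$ terms. Parseval's identity and (1) give $1/K-1/d\le\varepsilon^2/4$. Hence $K=\Omega(\min\{d,\varepsilon^{-2}\})$.

I do not know whether the term $d^\gamma/\varepsilon^2$ can be removed for directed inputs outside cases 1 and 3.
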